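\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\per}{\operatorname{per}}
\newcommand{\haf}{\operatorname{haf}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}

\title{Approximating Partition Functions with Unbalanced Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a multi-affine polynomial with non-negative coefficients and no zeros in a fixed sector around the positive orthant can be approximated at any positive point, within relative error $\epsilon$, in deterministic quasi-polynomial time. The algorithm needs only access to the coefficients and one monomial of the support, and the ratios of the coefficients are unrestricted. This gives deterministic quasi-polynomial approximation schemes for matchings of any given size in planar graphs with arbitrary weights, and for planar ferromagnetic Ising models in arbitrarily weak positive fields. We also prove that permanents and hafnians with entries between $n^{-\alpha}$ and $1$ can be approximated within relative error $1/n$ in deterministic polynomial time if $\alpha<1/2$, and in quasi-polynomial time if $\alpha=1/2$. For permanents, either conclusion for a single $\alpha>1/2$ would extend to all non-negative matrices.
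\end{abstract}

\section{Main results: polynomials with no zeros in a sector}\label{s1}

We study deterministic approximation of partition functions whose weights have very different sizes. Throughout, $n\geq 2$, $0<\epsilon<1$, and all inputs are rational. We say that $\widehat Q$ approximates $Q$ within \emph{relative error} $\epsilon$ if $\widehat Q=e^{\zeta}Q$ with $|\zeta|\leq\epsilon$.

\subsection{Sector-stable polynomials}
Let
$$P(z)=\sum_{S\subset\{1,\ldots,n\}}a_S\prod_{i\in S}z_i,\qquad a_S\geq 0.$$
For $0<\omega\leq\pi/2$, we call $P$ \emph{$\omega$-stable} if $P(z)\neq0$ whenever $z_i\neq 0$ and $|\arg z_i|<\omega$ for all $i$.

Barvinok's interpolation method \cite{Ba17}, see also \cite{PR17}, turns absence of zeros into a deterministic algorithm by continuing $\ln P$ analytically from an easy point. The degree of the approximation grows exponentially with the length of the zero-free region, measured in units of its width. For this reason the general scheme of \cite[Section 9.4]{Ba17} requires a chain of boundedly many discs. In a sector, such a chain changes the variables by a bounded factor only, and changing them by a factor $n^{\Omega(1)}$ costs time $\exp(n^{\Omega(1)})$.

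Randomized algorithms have no such limitation: Alimohammadi, Anari, Shiragur and Vuong \cite{AASV21} showed that sector stability yields rapidly mixing Markov chains for arbitrary weights. Our first result removes the limitation for deterministic algorithms.

\begin{thm}\label{main}
Fix $0<\omega\leq\pi/2$. Let $P$ be an $\omega$-stable polynomial whose coefficients have bit size at most $b$. There is a deterministic algorithm which, given $n$, $b$, $\epsilon$, an oracle $S\mapsto a_S$ and one set $S_0$ with $a_{S_0}>0$, approximates $P(1,\ldots,1)$ within relative error $\epsilon$ in time
$$\exp\left(O\left(\ln^8\frac{2nb}{\epsilon}\right)\right).$$
The implied constant depends only on $\omega$.
\end{thm}

Rescaling the variables gives $P(x)$ for any positive $x$. Homogeneous real stable polynomials are $\pi/2$-stable, so the theorem applies to every homogeneous strongly Rayleigh weight function. In particular, it counts the bases of any matroid with the half-plane property from an independence oracle. For general matroids, polynomially many deterministic queries cannot even achieve a factor $2^{o(n/\ln^2n)}$ \cite{ABF94}.

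The algorithm recovers the accuracy that analytic continuation loses. We show that a rough Taylor approximation of $\ln P$ near $y$ is enough to write $P(y)$, to much higher accuracy, as a non-negative combination of values at points of smaller entropy. These values are found recursively, and the recursion has depth $O(\ln^2n)$.

Several ingredients come from elsewhere. The entropy-reducing step is a discrete form of Eldan's stochastic localization \cite{El13}, and its use for derandomization is inspired by the polarizing walks of \cite{CHHL19}. Thinning weighted points by Carath\'eodory's Theorem is the recombination method of \cite{LL12}. Refreshing rough estimates along a slowly moving path follows \cite{JSV04}.

\subsection{Planar graphs}
Let $W=(w_{uv})$ be a non-negative symmetric $n\times n$ matrix with zero diagonal, viewed as a weighted graph. Its \emph{matching polynomial} is
\begin{equation}\label{Z}
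Z_W(x)=\sum_{M}\ \prod_{\{u,v\}\in M}w_{uv}\prod_{v\text{ not covered by }M}x_v,
\end{equation}
where $M$ ranges over all matchings. By the Heilmann--Lieb Theorem \cite{HL72}, $Z_W(x)\neq0$ if $\Re\,x_v>0$ for all $v$. Up to an explicit factor, the ferromagnetic \emph{Ising partition function} of a graph with edge set $E$ is
\begin{equation}\label{Ising}
\sum_{\sigma\in\{-1,1\}^n}\ \prod_{\{u,v\}\in E}(1+t_{uv}\sigma_u\sigma_v)\prod_v(1+x_v\sigma_v),\qquad 0<t_{uv},\,x_v<1.
\end{equation}

Both have randomized approximation schemes \cite{JS89,JS93}, and \cite{AASV21} gives one for matchings of a prescribed size in planar graphs. Exact counting of matchings in planar graphs is $\#P$-hard \cite{Je87}. Deterministic schemes are known for fixed weights and bounded degree \cite{B+07,PR17}, for fixed weights and arbitrary degree in quasi-polynomial time \cite{YZ26}, and, in bounded degree, for sizes below a fixed fraction of the maximum \cite{JPSS22}. For planar graphs we need none of these restrictions.

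\begin{thm}\label{planar}
For a planar graph, each of the following can be approximated within relative error $\epsilon$ in deterministic time $\exp(O(\ln^8(b/\epsilon)))$, where $b$ is the input size:
\begin{enumerate}
\item the sum \eqref{Z}, and the same sum restricted to matchings with a given number $k$ of edges, for arbitrary $w_{uv}\geq0$ and $x_v>0$;
\item the sum \eqref{Ising}.
\end{enumerate}
\end{thm}

To our knowledge, the best previous deterministic bound in this generality was the $2^{O(\sqrt n)}$ of exact computation by planar separators.

\section{Main results: permanents and hafnians}\label{s2}

In this section $L=\ln(2n/\epsilon)$, and running times omit a factor polynomial in the input size.

\subsection{Matrices with polynomially small entries}
The permanent of an $n\times n$ matrix and the hafnian of a symmetric $2n\times2n$ matrix are the total weights of the perfect matchings in the corresponding bipartite and complete graphs. Randomized schemes are known for non-negative permanents \cite{JSV04} and for perfect matchings in general graphs \cite{OA26}. For general non-negative permanents, deterministic polynomial time has recently reached factors $(1+\epsilon)^n$ \cite{DJ26} and $e^{o(n)}$ \cite{KLM26}.

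For entries in $[\delta,1]$ with $\delta>0$ fixed, Barvinok \cite{Ba17} obtained relative error $\epsilon$ in time $n^{O(L)}$, and Yi \cite{Yi26} made the time polynomial. We let $\delta$ decrease polynomially in $n$.

\begin{thm}\label{perm}
Let $A$ be an $n\times n$ matrix, or a symmetric $2n\times 2n$ matrix, with entries in $[\delta,1]$. Then $\per A$, respectively $\haf A$, can be approximated deterministically within relative error $\epsilon$ in time
$$n^{O\left(L+L^2/(\delta^2n)\right)},$$
with an absolute implied constant. If $0\leq\alpha<1/2$ is fixed, $\delta\geq n^{-\alpha}$ and $\epsilon\geq\exp(-n^{1/2-\alpha})$, then time $(n/\epsilon)^{O(1)}$ suffices.
\end{thm}

Thus the time is $n^{O(L^2)}$ at $\delta=n^{-1/2}$. Beyond the exponent $1/2$, the lower bound on the entries is of no help.

\begin{thm}\label{complete}
Fix $\alpha>1/2$. Suppose that permanents of $n\times n$ matrices with entries in $[n^{-\alpha},1]$ can be approximated within relative error $1/n$ in deterministic polynomial (respectively, quasi-polynomial) time. Then the permanent of every non-negative matrix can be approximated within relative error $\epsilon$ in deterministic time polynomial (respectively, quasi-polynomial) in the input size and $1/\epsilon$.
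\end{thm}

\subsection{The matching polynomial}
We derive Theorem \ref{perm} from the following statement, which is independent of Section \ref{s1} and assumes nothing about degrees.

\begin{thm}\label{match}
Suppose that $0\leq w_{uv}\leq1$ and $\Re\,x_v\geq\sigma>0$ for all $u,v$. Then $Z_W(x)$ can be approximated deterministically within relative error $\epsilon$ in time $n^{O(L+L^2/\sigma^2)}$. If $\sigma^2\geq n^{\nu}L$ for a fixed $\nu>0$, then time $(n/\epsilon)^{O(1)}$ suffices.
\end{thm}

At a fixed positive activity, a quasi-polynomial algorithm for all graphs is due to Yin and Zhang \cite{YZ26}, and we claim no novelty for that case. What we need is the dependence on $\sigma$, especially the polynomial bound.

\bigskip
In Section \ref{s3}, we prove Theorem \ref{main}, and in Section \ref{s4}, Theorem \ref{planar}.

In Section \ref{s5}, we prove Theorem \ref{match}, and in Section \ref{s6}, Theorems \ref{perm} and \ref{complete}.

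Section \ref{s7} lists what remains open.

\section{Proof of Theorem \ref{main}}\label{s3}

We write $\|\cdot\|$ for the $\ell^\infty$-norm. We use the Hurwitz Theorem on limits of zero-free functions and two other standard facts.
\begin{itemize}
\item[(A)] If $\Phi$ is holomorphic and $|\Phi(u)|\leq M$ for $\|u\|\leq R$, then its Taylor polynomial of total degree $d$ has error at most $M2^{-d}$ for $\|u\|\leq R/2$. This is the Cauchy estimate for $t\mapsto\Phi(tu)$.
\item[(B)] If $f$ is holomorphic with $\Re f>0$ in the disc $|t|<R$, then $|f'(0)/f(0)|\leq2/R$.
\end{itemize}

In this section, $C$ denotes sufficiently large constants. They and all implied constants depend only on $\omega$. Put
$$r=\sin\omega,\qquad\kappa=\left\lceil1+\frac4r\right\rceil,\qquad c=\frac1{8\kappa},\qquad\ell=\ln(n+1),\qquad\beta=\frac{c^2}{192\,\ell}.$$
Operations on vectors are coordinatewise. A positive vector $x=e^h$ defines a random set $X$ by $\Pr(X=S)=a_S\prod_{i\in S}x_i/P(x)$. Let $p_i=\Pr(i\in X)$ be its \emph{marginals}, let $v_i=p_i(1-p_i)$, and let $(\Gamma_{ij})$ be the covariance matrix of $\1_X$. Then $p$ and $\Gamma$ are the gradient and the Hessian of $F(h)=\ln P(e^h)$. The polynomial
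$$G_x(u)=\frac{P(x(1+u))}{P(x)}=\E\prod_{i\in X}(1+u_i)$$
has no complex zeros with $\|u\|<r$.

We first collect the consequences of stability that we need. Part (2) and the edge bound behind Part (4) are essentially in \cite{AASV21}.

\begin{lem}\label{basic}
The following hold for every positive $x$.
\begin{enumerate}
\item $|\ln G_x(u)|\leq n$ for $\|u\|\leq r/2$.
\item $\sum_j|\Gamma_{ij}|\leq\kappa v_i$ for every $i$.
\item If $S$ is any set and $\E|X\triangle S|\leq Y$, then $\Pr\left(|X\triangle S|>2Y+\kappa t\right)\leq e^{-t}$.
\item Given a non-zero $g\in{\mathbb Z}^n$, one can minimize $\sum_{i\in S}g_i$ over the sets with $a_S>0$ using $n^{O(1)}\|g\|$ oracle calls.
\end{enumerate}
\end{lem}
\pf The polynomial $t\mapsto G_x(tu)$ has at most $n$ roots $t_j$, all with $|t_j|\geq2$. Since $\ln G_x(u)=\sum_j\ln(1-1/t_j)$, Part (1) follows.

In Part (2) we may assume $v_i>0$. Write $G_x=A+(1+u_i)B$, where $A$ and $B$ do not involve $u_i$. For all $t>0$, the polynomial $A+tB$ has no zeros with $\|u\|<r$. By the Hurwitz Theorem, neither do $A$ and $B$. So $B/A$ omits $(-\infty,0]$, and (B) applied to $\sqrt{B/A}$ gives $\|\nabla\ln(B/A)(0)\|_1\leq4/r$. The $j$-th coordinate of this gradient, $j\neq i$, is $\Gamma_{ij}/v_i$, while $\Gamma_{ii}=v_i$.

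For Part (3), let $\psi(s)=\ln\E e^{s|X\triangle S|}$. Weighting by $e^{s|X\triangle S|}$ amounts to changing $x$. Applying Part (2) at the changed point, we get $\psi''\leq\kappa\sum_iv_i\leq\kappa\psi'$. Hence $\psi'(s)\leq Ye^{\kappa s}$ and $\psi(1/\kappa)\leq2Y/\kappa$. Now use the Markov inequality.

For Part (4), let $\1_S$ and $\1_T$ be adjacent vertices of the Newton polytope of $P$. The binomial $a_Sz^S+a_Tz^T$ is a limit of positive rescalings of $P$, so it is $\omega$-stable. This forces $|S\triangle T|\leq\pi/\omega$. A vertex that is not optimal has a better neighbor, so local search from $S_0$ finds the minimum in $O(n\|g\|)$ moves. \done

Since $\Gamma$ is symmetric, Part (2) implies
\begin{equation}\label{lip}
0\preceq\Gamma\preceq\frac\kappa4I,\qquad\|p(e^h)-p(e^{h'})\|_1\leq\frac\kappa4\|h-h'\|_1,\qquad v_i(e^h)\geq e^{-\kappa\|h-h'\|}v_i(e^{h'}).
\end{equation}

\subsection{Entropy and local models}
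We measure the difficulty of a point by a smoothed sum of marginal entropies,
$$V(x)=\sum_{i=1}^n\varphi(p_i(x)),\qquad\text{where}\quad\varphi(t)=\int_0^t\ln\frac{1-s+1/n}{s+1/n}\,ds.$$
The function $\varphi$ is concave on $[0,1]$ and symmetric about $1/2$. Also $\varphi(1/2)\geq\int_0^{1/2}\frac23(1-2s)\,ds=1/6$. With $\bar t=\min\{t,1-t\}$, we have
\begin{equation}\label{phi}
|\varphi'|\leq\ell,\qquad\frac1{\bar t+1/n}\leq-\varphi''(t)\leq2n,\qquad\frac{\bar t}3\leq\varphi(t)\leq\ell\,\bar t.
\end{equation}
In particular, $V\leq2\ell\sum_iv_i\leq n^2$.

A \emph{$\xi$-model at $x$} is a polynomial $f$ with rational coefficients such that
$$|\ln G_x(u)-f(u)|\leq\xi\qquad\text{for all complex }u\text{ with }\|u\|\leq4c.$$
We have $p_i(x(1+u))=(1+u_i)\,\partial_i\ln G_x(u)$. By the Cauchy estimate, a $\xi$-model therefore gives the marginals within $\xi/c$ at all real points $x(1+u)$ with $\|u\|\leq2c$.

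Accurate values of $P$ produce a model.

\begin{lem}\label{model}
Let $0<\xi<1$, $d=\lceil\log_2(2n/\xi)\rceil$ and $\eta=c/(4n^2)$. Call the points $x(1+\eta\1_U)$ with $|U|\leq d$ the \emph{nodes} of $x$. From the values of $P$ at the nodes, known within relative error $n^{-Cd}$, one can compute a $\xi$-model at $x$ with $n^{O(d)}$ arithmetic operations.
\end{lem}
\pf We have $G_x(u)=\sum_Tm_Tu^T$, where $m_T=\Pr(T\subset X)\in[0,1]$ and
$$m_T=\eta^{-|T|}\sum_{U\subset T}(-1)^{|T\setminus U|}G_x(\eta\1_U).$$
By Lemma \ref{basic}(1) and (A), the Taylor polynomial of $\ln G_x$ of degree $d$ has error at most $\xi/2$ for $\|u\|\leq4c$. It is the sum of the terms $(-1)^{j-1}j^{-1}\prod_{i=1}^jm_{T_i}u^{T_i}$ over the at most $(2n)^d$ sequences of non-empty sets with $|T_1|+\ldots+|T_j|\leq d$. These two formulas magnify the input errors by at most $n^{O(d)}$. \done

By \eqref{lip}, the marginals at a node of $x$ are within $\ell^1$-distance $1/n$ of $p(x)$. So $V\leq V(x)+1$ at every node.

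Conversely, a model produces accurate values, if we can evaluate $P$ where $V$ is smaller. This is the main step. Note that $\epsilon_0$ below may be much smaller than $\xi$.

\begin{lem}\label{split}
Let $\xi\leq c/(10n^3)$, $0<\epsilon_0<1/2$ and $B\geq C\ell^3\ln(n/\epsilon_0)$. Suppose we are given a $\xi$-model $f$ at $x$ and a point $y=x(1+u^0)$ with $\|u^0\|\leq c$ and $V(y)\leq B$. Then one can find $n^{O(\ln(n/\epsilon_0))}$ points $y^j=x(1+u^j)$ and weights $\lambda_j\geq0$ such that
$$\|u^j\|\leq2c,\qquad V(y^j)\leq(1-2\beta)B,$$
and $\sum_j\lambda_jP(y^j)$ approximates $P(y)$ within relative error $\epsilon_0$. The time is polynomial in $n^{\ln(n/\epsilon_0)}$ and the size of the data.
\end{lem}
\pf Write $G=G_x$, regard $p$, $v_i$ and $V$ as functions of $u$, and let $\theta=1/(12\kappa^2\ell^2)$. We keep a list of points $u$ with weights $\lambda(u)\geq0$, starting from $u^0$ with weight $1$. We follow the two sums
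$$\Sigma_1=\sum_u\lambda(u)G(u)\qquad\text{and}\qquad\Sigma_2=\sum_u\lambda(u)G(u)e^{\theta V(u)}.$$
For $k=1,\ldots,n$ in turn, we split the list and then thin it.

\emph{Splitting.} Replace each $u$ by the two points $u^\pm=u\pm ce_k$, each with half of its weight. Since $G$ is affine in $u_k$, the sum $\Sigma_1$ is unchanged. With $c_k=c/(1+u_k^0)$, we have
$$\pi^\pm:=\frac{G(u^\pm)}{2G(u)}=\frac{1\pm c_kp_k}2\qquad\text{and}\qquad p_i(u^\pm)=p_i\pm\frac{c_k\Gamma_{ik}}{1\pm c_kp_k},$$
where the right sides are evaluated at $u$. Regard $\pi^\pm$ as probabilities. Every $p_i$ then has an increment of mean zero, so by concavity $\varphi(p_i)$ does not increase on average. The increment of $p_k$ has variance at least $c_k^2v_k^2$ and absolute value at most $v_k$. By \eqref{phi}, $\varphi''\leq-1/(3v_k+1/n)$ between $p_k(u^-)$ and $p_k(u^+)$. Hence the increment $\Delta$ of $V$ satisfies
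$$\E\Delta\leq-\frac{c_k^2v_k^2}{2(3v_k+1/n)}\leq-\frac{c_k^2}6\left(v_k-\frac1n\right).$$
By Lemma \ref{basic}(2), $|\Delta|\leq2c_k\kappa\ell v_k$, so $\Delta^2\leq c_k^2\kappa^2\ell^2v_k$. As $e^s\leq1+s+s^2$ for $|s|\leq1$, we obtain
$$\E e^{\theta\Delta}\leq\exp\left(-\frac{\theta c_k^2v_k}{12}+\frac\theta n\right).$$
The logarithms of $x(1+u)$ and $y$ are within distance $2c$, so \eqref{lip} gives $c_k^2v_k\geq c^2v_k(y)/2$. Therefore the $n$ splittings together multiply $\Sigma_2$ by at most
$$\exp\left(\theta-\frac{\theta c^2}{24}\sum_kv_k(y)\right)\leq\exp\bigl(\theta-4\beta\theta V(y)\bigr).$$

\emph{Thinning.} Let $D=\lceil\log_2(Cn/\epsilon_0)\rceil$. At each point of the list, we use the model to compute two positive rational numbers:
\begin{itemize}
\item $E_1(u)$, approximating $e^{f(u)}$ within relative error $2^{-D}$;
\item $E_2(u)$, approximating $G(u)e^{\theta V(u)}$ within relative error $1/n$.
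\end{itemize}
By Carath\'eodory's Theorem for cones, there are non-negative weights on at most $(n+1)^D+1$ points of the list that preserve
$$\sum_u\lambda(u)E_2(u)\qquad\text{and}\qquad\sum_u\lambda(u)E_1(u)Q(u)\quad\text{for all polynomials }Q\text{ with }\deg Q\leq D.$$
We find such weights by linear algebra and drop the other points. They are obtained from the old weights by one matrix of ratios of minors with a common denominator, so their bit size grows only additively with $k$.

Thinning multiplies $\Sigma_2$ by at most $e^{2/n}$. To see its effect on $\Sigma_1$, note that $Ge^{-f}$ is holomorphic and bounded by $2$ for $\|u\|\leq4c$. By (A), its Taylor polynomial $Q$ of degree $D$ satisfies $G/E_1=Q+O(2^{-D})$ on the list, where also $G/E_1\geq1/2$. The algorithm need not know $Q$. It follows that thinning multiplies $\Sigma_1$ by $1+O(2^{-D})$.

\emph{Discarding.} After the $n$ rounds,
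$$\Sigma_1=\left(1+O(n2^{-D})\right)G(u^0)\qquad\text{and}\qquad\Sigma_2\leq e^{3+\theta(1-4\beta)B}\,G(u^0).$$
We compute $V$ within $1$ at each point from the model, and discard the point if the result exceeds $(1-3\beta)B+1$. The remaining points have $V\leq(1-3\beta)B+2\leq(1-2\beta)B$. The discarded points have $V>(1-3\beta)B$, so they contribute at most $e^{3-\theta\beta B}G(u^0)$ to $\Sigma_1$. Since $\theta\beta=\Omega(\ell^{-3})$, the total relative error is at most $\epsilon_0$. \done

\subsection{Moving along a segment of marginals}
Lemmas \ref{model} and \ref{split} let us carry a model along a path, as long as $V$ stays small on it. We arrange this by making the path almost straight in the space of marginals.

\begin{lem}\label{path}
Let $K\geq1$ and $h',h''\in[-K,K]^n$. One can generate a sequence $h'=h^0,h^1,\ldots$ of $(nK)^{O(1)}$ points, ending at $h''$, such that
$$\|h^{k+1}-h^k\|\leq c/4,\qquad\|h^k\|\leq n^4K-1,$$
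and $\nabla F(h^k)$ lies within $\ell^1$-distance $1/n$ of the segment joining $\nabla F(h')$ to $\nabla F(h'')$. Computing $h^{k+1}$ requires only the points $h'$, $h''$, $h^k$ and the marginals at them, within error $(nK)^{-C}$. Rounding errors of that size are allowed.
\end{lem}
\pf Let $\gamma=1/(2n^4K)$ and $M(h)=\nabla F(h)+\gamma h$. Write $p'=\nabla F(h')$ and $p''=\nabla F(h'')$. For $0\leq t\leq1$, put
$$q_t=(1-t)p'+tp'',\qquad\bar h_t=(1-t)h'+th'',\qquad m_t=q_t+\gamma\bar h_t.$$
By strong convexity, $M(h_t)=m_t$ has a unique solution $h_t$, and $h_0=h'$, $h_1=h''$. Let $g=\nabla F(h_t)$. Since $\nabla F$ is monotone,
\begin{equation*}
\begin{split}
0&\leq(1-t)\langle g-p',h_t-h'\rangle+t\langle g-p'',h_t-h''\rangle\\
&=\langle g-q_t,h_t-\bar h_t\rangle+t(1-t)\langle p'-p'',h'-h''\rangle\ \leq\ -\frac{\|g-q_t\|_2^2}\gamma+\frac{nK}2.
\end{split}
\end{equation*}
Hence $\|g-q_t\|_1\leq1/(2n)$ and $\|h_t-\bar h_t\|_2\leq n^{5/2}K$.

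It remains to follow the curve $h_t$. For $0\leq k<N$, put
$$\rho_k=M(h^k)-m_{k/N}\qquad\text{and}\qquad h^{k+1}=h^k-\rho_k/\kappa+\tau_k,$$
where $\tau_k$ is the computational error. By \eqref{lip}, $M(h^{k+1})-M(h^k)=H_k(h^{k+1}-h^k)$ for a symmetric matrix with $\gamma I\preceq H_k\preceq\kappa I$. Thus
$$\|\rho_{k+1}\|_2\leq\left(1-\frac\gamma\kappa\right)\|\rho_k\|_2+\zeta,\qquad\text{where}\quad\zeta=\kappa\max_k\|\tau_k\|_2+\frac{\|m_1-m_0\|_2}N.$$
As $\rho_0=0$, we get $\|\rho_k\|_2\leq\kappa\zeta/\gamma$ and $\|h^k-h_{k/N}\|_2\leq\kappa\zeta/\gamma^2$ for $k\leq N$. With $N=\lceil(nK)^{C}\rceil$ and $C$ large, these bounds are below any prescribed negative power of $nK$. We append $h''$ to the sequence, and all claims follow. \done

\subsection{The algorithm}
Let $L=\ln(2nb/\epsilon)$. We choose, in this order,
$$J=\left\lceil\frac{2\ln n}{\ln(1+\beta)}\right\rceil=O(L^2),\qquad K=(2b+3n)\ln4,\qquad K_j=n^{4(J-j)}K=e^{O(L^3)},$$
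$$\xi=e^{-C_1L^3},\qquad\epsilon_0=e^{-C_2L^4},\qquad B_j=C_3L^7(1+\beta)^j\qquad(0\leq j\leq J).$$
We take $C_1$ so large that $\xi$ suits Lemma \ref{split} and accuracy $\xi/c$ suits Lemma \ref{path} for every $K_j$. Then $d=O(L^3)$ in Lemma \ref{model}. We take $C_2$ so large that $(J+1)\epsilon_0$ is below both $\epsilon$ and the tolerance of Lemma \ref{model}. Finally, we take $C_3$ so large that Lemma \ref{split} applies to all $B\geq B_0$ and $\beta B_0\geq4$.

By induction on $j$, we construct a procedure with the following guarantee.

\medskip
\emph{Given $x$ with $V(x)\leq B_j$ and $\|\ln x\|\leq K_j$, and given the marginals $p(x)$ within $\xi/c$, it returns $P(x)$ within relative error $(j+1)\epsilon_0$.}
\medskip

For $j=0$, let $S$ consist of the indices whose given marginal exceeds $1/2$. By \eqref{phi}, $\E|X\triangle S|\leq3B_0+1$. By Lemma \ref{basic}(3), it suffices to add up the monomials of $P(x)$ within Hamming distance $O(B_0)$ of $S$.

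Let $j\geq1$ and $p=p(x)$. We proceed in three steps.

\emph{Step 1: choosing a vertex.} Compute $g\in n^{-1}{\mathbb Z}^n$ with $|g_i-\varphi'(p_i)|\leq1/n$. By Lemma \ref{basic}(4), find $S$ with $a_S>0$ minimizing $\langle g,\1_S\rangle$. The vector $p$ lies in the Newton polytope, so $\langle g,\1_S-p\rangle\leq0$ and $\langle\varphi'(p),\1_S-p\rangle\leq1$. By concavity,
\begin{equation}\label{seg}
\sum_i\varphi(q_i)\leq B_j+1\qquad\text{for all }q\text{ on the segment joining }\1_S\text{ to }p.
\end{equation}

\emph{Step 2: the first model.} Let $h'_i=K$ for $i\in S$ and $h'_i=-K$ otherwise. At $e^{h'}$, we have $\Pr(X\neq S)\leq4^b2^ne^{-K}\leq n^{-2}$. So the marginals there are within $\ell^1$-distance $1/n$ of $\1_S$, and $\E|X\triangle S|\leq1$ at every node of $e^{h'}$. We evaluate $P$ at these nodes within relative error $\epsilon_0$ by direct summation, using Lemma \ref{basic}(3). Lemma \ref{model} then gives a $\xi$-model at $e^{h'}$.

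\emph{Step 3: moving the model.} We follow the sequence of Lemma \ref{path} from $h'$ to $\ln x$, rounding so that each $e^{h^k}$ is rational. Suppose we have a $\xi$-model at $e^{h^k}$. It supplies the marginals needed to compute $h^{k+1}$. The marginals at $e^{h^{k+1}}$ are within $\ell^1$-distance $2/n$ of the segment in \eqref{seg}. So every node $y$ of $e^{h^{k+1}}$ satisfies
$$V(y)\leq B_j+4\qquad\text{and}\qquad y=e^{h^k}(1+u^0)\quad\text{with}\quad\|u^0\|\leq c.$$
Apply Lemma \ref{split} to $y$ with $B=B_j+4$. The resulting points have
$$V\leq(1-2\beta)(B_j+4)\leq(1-\beta)B_j\leq B_{j-1}.$$
Their logarithms have norm at most $n^4K_j=K_{j-1}$, and the model supplies their marginals within $\xi/c$. So the procedure of level $j-1$ applies to them. Since the weights are non-negative, we obtain $P(y)$ within relative error $j\epsilon_0+\epsilon_0$. This error does not depend on $k$. Having treated all nodes, we get a $\xi$-model at $e^{h^{k+1}}$ from Lemma \ref{model}. The last point $x$ is one of its own nodes, and we return the value found there. This completes the induction.

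\medskip
We run level $J$ at $x=(1,\ldots,1)$. The marginals are not known there, but they served only to keep $V$ small along the path, and $V\leq n^2\leq B_J$ everywhere. So in this one call we take $S=S_0$ and move along the straight segment from $h'$ to $0$ in steps of size at most $c/4$.

A call of level $j\geq1$ has $e^{O(L^3)}$ steps, $n^{O(L^3)}$ nodes per step and $n^{O(L^4)}$ recursive calls per node. The depth is $O(L^2)$, so there are $e^{O(L^7)}$ calls in total. A call of level $0$ adds up $n^{O(L^7)}=e^{O(L^8)}$ monomials. Returned values are rounded, and all numbers have $e^{O(L^5)}$ bits. The total time is $e^{O(L^8)}$. \done

\section{Proof of Theorem \ref{planar}}\label{s4}

Let $P_k$ be the part of $Z_W$ coming from matchings with $k$ edges, and let $k_0$ be the largest $k$ with $P_k\not\equiv0$. We recall from \cite{AASV21} why $P_k$ is $\pi/4$-stable for $k\leq k_0$. Fix $z$ with $|\arg z_v|<\pi/4$ for all $v$, and let
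$$g(s)=\sum_kP_k(z)s^k=s^{n/2}Z_W\left(z/\sqrt s\right).$$
We have $g(0)\neq0$, so by the Heilmann--Lieb Theorem all roots of $g$ lie in the half-plane $\Re\,s<0$. Letting $s\to+\infty$ and applying the Hurwitz Theorem in $z$, we see that $P_{k_0}(z)\neq0$. By the Gauss--Lucas Theorem, $g^{(k)}(0)\neq0$ for all $k\leq k_0$, as claimed.

Each coefficient of $P_k$ is a weighted count of perfect matchings in an induced subgraph. For a planar graph it is computed in polynomial time by a Pfaffian \cite{Ka67}. Any matching with $k$ edges of positive weight provides $S_0$. Theorem \ref{main}, applied to $z\mapsto P_k(xz)$, approximates $P_k(x)$. Summing over $k$ completes Part (1).

For Part (2), the polynomial \eqref{Ising} in $x$ is $\pi/2$-stable by the Lee--Yang Theorem \cite{LY52}. Its coefficient $a_S$ is $2^n\sum_H\prod_{e\in H}t_e$, summed over the edge sets $H$ whose vertices of odd degree form $S$. In particular, $a_\emptyset>0$. Linear algebra modulo $2$ finds one such set $H_0$ or shows that $a_S=0$. The substitution $H\mapsto H\triangle H_0$ turns $a_S$ into an explicit multiple of a weighted count of even subgraphs, with $t_e$ inverted on $H_0$. For a planar graph this is again a Pfaffian \cite{Fi66}, and Theorem \ref{main} applies. \done

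\section{Proof of Theorem \ref{match}}\label{s5}

Apart from $\|\cdot\|$ and (B), the notation of Section \ref{s3} is no longer in force. Let
$$H_b=\{x\in{\mathbb C}^n:\ \Re\,x_v>b\text{ for all }v\},\qquad Z=Z_W,\qquad R_v=\partial_vZ/Z.$$
The derivative $\partial_vZ$ is the matching polynomial of the graph with $v$ deleted. Denoting the ratios of that graph by $R_u^{-v}$, we have the Heilmann--Lieb recursion
\begin{equation}\label{rec}
\frac1{R_v}=x_v+\sum_{u\neq v}w_{uv}R_u^{-v}.
\end{equation}
By induction, $\Re R_v>0$ and $|R_v|\leq1/\Re\,x_v$ on $H_0$. Deleting the vertices one at a time writes $Z$ as a product of $n$ factors of the form $1/R_v$. So it suffices to approximate one such factor within relative error $\epsilon/n$.

Let $g_v=\ln R_v$, let $w_v$ be the $v$-th column of $W$, and let $D_v$ be the derivative in the direction $w_v$. The sum in \eqref{rec} equals $D_v\ln\partial_vZ$, and hence
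\begin{equation}\label{pde}
\frac1{R_v}=x_v+D_vg_v+\sum_uw_{uv}R_u.
\end{equation}
Without the term $D_vg_v$, this is the well-known quadratic vector equation \cite{AEK19}. We include the standard proof of the facts we need.

\begin{lem}\label{qve}
For $y\in H_0$ there is a unique $\rho(y)\in H_0$ with $1/\rho_v=y_v+\sum_uw_{uv}\rho_u$ for all $v$. The map $\gamma=\ln\rho$ is holomorphic, and it is $(2/b)$-Lipschitz on $H_b$ in the $\ell^\infty$-norm. For $y\in H_1$, it can be computed within error $\tau$ in time polynomial in the input size and $\ln(1/\tau)$.
\end{lem}
\pf Let $y\in H_b$ and $T(\rho)_v=(y_v+\sum_uw_{uv}\rho_u)^{-1}$. Then $T$ maps $H_0$ into $\{\rho\in H_0:\|\rho\|\leq1/b\}$. On the latter set, consider
$$\Delta(\rho,\rho')=\max_v\frac{|\rho_v-\rho'_v|}{\sqrt{\Re\,\rho_v\ \Re\,\rho'_v}}\ \geq\ b\,\|\rho-\rho'\|.$$
This quantity is invariant under coordinatewise inversion. Since $\sum_uw_{uv}\Re\,\rho_u\leq n/b$, the Cauchy--Schwarz inequality gives
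$$\Delta(T\rho,T\rho')\leq\frac n{n+b^2}\,\Delta(\rho,\rho').$$
So the iterates of $T$ started at $1/y$ converge geometrically, and locally uniformly in $y$, to the unique solution. The Lipschitz bound follows from (B). For $b=1$ we need polynomially many iterations, each magnifying rounding errors by at most $n$, so polynomially many bits suffice. \done

Next, we restore the omitted term by iteration. The point is that $\|w_v\|\leq1$, whatever the degree of $v$.

\begin{lem}\label{iter}
Let $m\geq1$ be an integer, let $a\geq\sqrt{128m}$, and put $\theta=64m/a^2\leq1/2$. If $\Re\,x_v\geq a$ for all $v$, then $g(x)$ can be computed within error $2\theta^m$ in time $(n+1)^m$ times a polynomial in $m$ and the input size.
\end{lem}
\pf For a vector function $f$, put
$$(Df)_v=D_vf_v\qquad\text{and}\qquad(D^\eta f)_v(x)=\frac{f_v(x+\eta w_v)-f_v(x)}\eta,\qquad\text{where}\quad\eta=\frac{\theta^m}2.$$
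By (B), $\|Dg\|\leq2/b$ on $H_b$. Thus \eqref{pde} gives $g(x)=\gamma(x+Dg(x))$ on $H_{a/2}$. The Cauchy estimate gives $|D_v^2g_v|\leq32/a^2$ on $H_{a/2}$, so $\|D^\eta g-Dg\|\leq\eta$ there. Moreover, $(D^\eta f)_v$ is an average of $D_vf_v$ along a direction with non-negative coordinates. Hence, if $f$ is holomorphic with $\|f\|\leq E$ on $H_b$, then $\|D^\eta f\|\leq E/s$ on $H_{b+s}$.

Let $s=a/(4m)$ and define
\begin{equation}\label{scheme}
g^{(0)}=\gamma,\qquad g^{(j+1)}(x)=\gamma\left(x+D^\eta g^{(j)}(x)\right).
\end{equation}
We claim that for $j\leq m$, the function $g^{(j)}$ is holomorphic on $H_{a/2+js}$ and satisfies $\|g^{(j)}-g\|\leq\theta^j$ there. For $j=0$, the error is at most $(8/a)(4/a)\leq1$. Suppose the claim holds for some $j<m$. On $H_{a/2+(j+1)s}$, we then have
$$\|D^\eta g^{(j)}-Dg\|\leq\frac{4m\theta^j}a+\eta\leq\frac a{16}\qquad\text{and}\qquad\|Dg\|\leq\frac a{32}.$$
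So both arguments of $\gamma$ lie in $H_{3a/8}\subset H_{a/4}$, and
$$\|g^{(j+1)}-g\|\leq\frac8a\left(\frac{4m\theta^j}a+\eta\right)\leq\frac{\theta^{j+1}}2+\frac{\theta^m}2\leq\theta^{j+1}.$$
This proves the claim.

We evaluate $g^{(m)}(x)$ by the recursion \eqref{scheme}, which branches $n+1$ ways. Each level magnifies numerical errors by at most $2/\eta$. If every value of $\gamma$ is computed within $(\eta/3)^{m+2}$, then the arguments stay in $H_{a/4}$ and the total numerical error is below $\theta^m$. \done

Lemma \ref{iter} can deliver $\Omega(a^2)$ correct digits at distance $a$ from the boundary of $H_0$. Returning to distance $\sigma$ divides their number by only $O(a/\sigma)$.

\begin{lem}\label{blaschke}
For integers $A\geq2$ and $N\geq1$, let $s_i=1-i/(AN)$ for $i=1,\ldots,N$. There are explicit rational numbers $c_i$ with $|c_i|\leq9^N$ such that
$$\left|\psi(0)-\sum_ic_i\psi(s_i)\right|\leq e^{-N/(2A)}$$
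for every holomorphic $\psi$ with $|\psi|\leq1$ in the unit disc.
\end{lem}
\pf Let $B(s)=\prod_i(s_i-s)/(1-s_is)$ and $c_i=-B(0)/(s_iB'(s_i))$. Apply the residue theorem to $\psi(s)B(0)/(sB(s))$ on circles tending to $|s|=1$. This bounds the error by $B(0)=\prod_is_i\leq e^{-N/(2A)}$. Also,
$$|c_i|\leq\prod_{j\neq i}\frac{1-s_is_j}{|s_i-s_j|}\leq\prod_{j\neq i}\frac{i+j}{|i-j|}=\frac{(N+i)!}{2\,i!\,i!\,(N-i)!}\leq9^N.$$ \done

\subsection{Completion of the proof}
If $\sigma<1/n$, direct enumeration meets the time bound, so assume $\sigma\geq1/n$. For $|s|<1$, let
$$\psi(s)=\frac\sigma{2n}\sum_{u\neq v}w_{uv}R_u^{-v}\left(x+\frac{\sigma s}{1-s}\1\right).$$
The argument lies in $H_{\sigma/2}$, so $|\psi|\leq1$. By \eqref{rec} and $|1/R_v(x)|\geq\sigma$, it suffices to find $\psi(0)$ within $\epsilon\sigma^2/(4n^2)$, which is at least $2e^{-4L}$. Choose
$$A=2+\left\lceil7000L/\sigma^2\right\rceil,\qquad N=\lceil8AL\rceil,\qquad m=6N,\qquad a=\sigma A.$$
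Then $a^2\geq128m$, and at $s=s_i$ all coordinates of the argument have real part at least $a$. Lemma \ref{iter} gives each $\psi(s_i)$ within $2^{2-m}$. Lemma \ref{blaschke} then gives $\psi(0)$ within
$$e^{-4L}+N9^N2^{2-m}\leq2e^{-4L}.$$
Since $m=O(L+L^2/\sigma^2)$, the first claim follows.

Now suppose that $\sigma^2\geq n^\nu L$, where we may assume that $n$ is large in terms of $\nu$. Apply Lemma \ref{iter} directly, with $a=\sigma$ and $m=\lceil4L/(\nu\ln n)\rceil$. Then $\theta\leq n^{-\nu/2}$, so $2\theta^m\leq2e^{-2L}\leq\epsilon/n$, while $(n+1)^m=(n/\epsilon)^{O(1)}$. \done

\section{Proofs of Theorems \ref{perm} and \ref{complete}}\label{s6}

For a weighted graph $W$ on $2n$ vertices, let $\mu_k$ be the total weight of its matchings with $n-k$ edges, and let
$$Y_W(t)=\sum_{k=0}^n\mu_kt^k=Z_W\left(\sqrt t\,\1\right).$$
When dealing with permanents, we identify an $n\times n$ matrix with its bipartite graph. We write $J$ for a matrix of ones.

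\subsection{Proof of Theorem \ref{perm}}
Let $W=A-\delta J$, ignoring the diagonal in the case of the hafnian. Expanding $a_{ij}=w_{ij}+\delta$, we get
\begin{equation*}
\begin{split}
\per A&=\sum_kk!\,\delta^k\mu_k=\int_0^\infty e^{-s}\,Y_W(\delta s)\,ds,\\
\haf A&=\sum_k(2k-1)!!\,\delta^k\mu_k=\int_0^\infty\frac{e^{-s}}{\sqrt{\pi s}}\,Y_W(2\delta s)\,ds.
\end{split}
\end{equation*}
After normalization, the sum defines a random index $k$ and the integrand is the density of a random variable $s$. Given $k$, the variable $s$ has the Gamma distribution of shape $k+1$, respectively $k+1/2$.

Now $\E2^{-k}$ is the factor by which the permanent or hafnian changes when $\delta/2$ is subtracted from every entry. As $a_{ij}\leq1$,
$$\E e^{-s}\leq\E2^{-k}\leq(1-\delta/2)^n.$$
Also $\E e^{s/2}\leq2^{n+1}$. If $\delta n\geq8L$, the Markov inequality shows that the interval
$$\delta n/4\leq s\leq2n+2+4L$$
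carries all but a fraction $2e^{-2L}$ of the integral. On this interval, the logarithmic derivative of the integrand is $O(n)$, so a Riemann sum with $(n/\epsilon)^{O(1)}$ terms suffices. We compute each term by Theorem \ref{match} with $\sigma^2\geq\delta^2n/4$. If $\delta n<8L$, then $L^2/(\delta^2n)>n/64$, and direct enumeration meets the bound.

Under the hypotheses of the second claim, $L=O(n^{1/2-\alpha})$ and $\sigma^2\geq n^{1-2\alpha}/4$. For large $n$ we then have $\delta n\geq8L$, and the polynomial case of Theorem \ref{match} applies with $\nu=(1/2-\alpha)/2$. \done

\subsection{Proof of Theorem \ref{complete}}
\emph{Step 1.} Let $W$ be an $n\times n$ matrix with entries in $[0,\lambda]$, where $\lambda$ is a positive integer. We show that one call of the assumed algorithm, on a matrix of size $(n\lambda/\epsilon)^{O(1)}$, gives $Z_W(\1)$ within relative error $\epsilon$.

Put $B=W/\lambda$ and $t=1/\lambda$, so that $Z_W(\1)=\lambda^nY_B(t)$. For a large integer $q$, let $M=\lambda q^2$ and $\delta=1/(\lambda q)$, so that $\delta^2M=t$. Let $B'$ have entries $\max\{b_{ij},\delta\}$, and consider the $(n+M)\times(n+M)$ matrix
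$$A=\begin{pmatrix}B'&\delta J\\ \delta J&J\end{pmatrix}.$$
Its entries lie in $[(n+M)^{-\alpha},1]$ once $M^{2\alpha-1}\geq\lambda$. Sorting permutations by the number $k$ of rows of $B'$ matched outside $B'$, we get
$$\per A=M!\sum_k\mu_k(B')\,\delta^{2k}M(M-1)\cdots(M-k+1)=M!\left(1-O(n^2/M)\right)Y_{B'}(t).$$
The inequality $\sum_j\binom kj^2j!\,\delta^jt^{k-j}\leq(t+n\delta)^k$ gives
$$Y_B(t)\leq Y_{B'}(t)\leq Y_{B+\delta J}(t)\leq Y_B(t+n\delta)\leq(1+n/q)^n\,Y_B(t).$$
So $q=(n\lambda/\epsilon)^{O(1)}$ suffices.

\emph{Step 2.} We pass to an arbitrary non-negative $A$ by the vertex scaling of Dong and Jain \cite{DJ26}; see also \cite{KLM26}. We may assume that $\per A>0$. After normalizing and replacing the zeros by a small number of polynomial bit size, we may also assume that all entries lie in $[a_0,1]$ with $a_0>0$.

For $h\in{\mathbb R}^{2n}$, let
$$\Psi(h)=\ln Z_A(e^h)=\sum_vh_v+\ln Z_{W(h)}(\1),\qquad\text{where}\quad W(h)_{ij}=a_{ij}e^{-h_i-h_j}.$$
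Then $\Psi$ is convex, $\Psi\geq\ln\per A$, and $\partial_v\Psi$ is the probability that $v$ is uncovered in the associated random matching. Let $\eta=\epsilon/(4n)$. The point $\eta\1$ lies in the relative interior of the Newton polytope of $Z_A$, so $\nabla\Psi(h^*)=\eta\1$ for some $h^*$. At $h^*$, the matching is perfect with probability at least $1-\epsilon/2$. Hence $\Psi(h^*)\leq\ln\per A+\epsilon$.

Let $W=W(h^*)$. The edge $ij$ has probability $w_{ij}\Pr(i\text{ and }j\text{ are uncovered})$. For vertices on opposite sides, these two events are positively correlated \cite{HL72}, and therefore $w_{ij}\leq\eta^{-2}$. Each vertex lies on an edge of probability at least $1/(2n)$, and so of weight at least $1/(2n)$. Adding a constant to the row coordinates of $h^*$ and subtracting it from the column coordinates changes nothing, so we may let the smallest row coordinate be $0$. The two bounds on the weights then give $\|h^*\|\leq K:=\ln(2n/(a_0\eta^2))$. Thus $h^*$ lies in the polytope
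$$\mathcal P=\left\{h:\ \|h\|\leq K,\quad h_i+h_j\geq\ln(a_{ij}\eta^2)\ \text{ for all }i,j\right\},$$
whose right sides we round outward to integers.

On $\mathcal P$, the entries of $W(h)$ are $O(n^2/\epsilon^2)$. So Step 1 computes $\Psi$ with inverse polynomial accuracy. Applied with one row or column set to zero, it computes $\nabla\Psi$ as well.

We minimize $\Psi$ on $\mathcal P$ by the Frank--Wolfe method. Let $\Delta=O(nK)$ bound the $\ell^1$-diameter of $\mathcal P$. At each step, compute the gradient within $\epsilon/\Delta$, minimize the resulting linear function on $\mathcal P$, and move a fraction $\tau=\epsilon/\Delta^2$ of the way to the minimizer. Since $\langle u,\nabla^2\Psi\,u\rangle\leq\|u\|_1^2$, a gap $E$ to the minimum becomes at most $(1-\tau)E+3\tau\epsilon/2$. After polynomially many steps, we know $\ln\per A$ within $O(\epsilon)$. Rescaling $\epsilon$ finishes the proof. \done

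\section{Concluding remarks}\label{s7}

\subsection{Arbitrary non-negative permanents}
We do not obtain a deterministic scheme for all non-negative permanents. Theorem \ref{main} does not apply to the permanent as a polynomial in the entries. Already a cycle of length $2n$ gives a binomial that is $\omega$-stable only for $\omega\leq\pi/(2n)$. The polynomial $Z_W$ is $\pi/2$-stable for every graph, but its coefficients are themselves hafnians. Planarity served only to compute them.

\subsection{Polynomial time}
We made no attempt to optimize the exponent $8$ in Theorem \ref{main}, and we do not know whether polynomially many oracle calls suffice. We also leave open whether Theorem \ref{perm} at $\delta=n^{-1/2}$ and Theorem \ref{match} at $\sigma=1$ hold with polynomial running time.

\begin{thebibliography}{99}
\bibitem{AEK19} O. Ajanki, L. Erd\H{o}s and T. Kr\"uger, Quadratic vector equations on complex upper half-plane, \emph{Mem. Amer. Math. Soc.} 261 (2019).
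\bibitem{AASV21} Y. Alimohammadi, N. Anari, K. Shiragur and T.-D. Vuong, Fractionally log-concave and sector-stable polynomials: counting planar matchings and more, \emph{STOC} 2021.
\bibitem{ABF94} Y. Azar, A. Broder and A. Frieze, On the problem of approximating the number of bases of a matroid, \emph{Inform. Process. Lett.} 50 (1994).
\bibitem{Ba17} A. Barvinok, Approximating permanents and hafnians, \emph{Discrete Analysis} 2017:2.
\bibitem{B+07} M. Bayati, D. Gamarnik, D. Katz, C. Nair and P. Tetali, Simple deterministic approximation algorithms for counting matchings, \emph{STOC} 2007.
\bibitem{CHHL19} E. Chattopadhyay, P. Hatami, K. Hosseini and S. Lovett, Pseudorandom generators from polarizing random walks, \emph{Theory Comput.} 15 (2019).
\bibitem{DJ26} D. Dong and V. Jain, A deterministic $(1+\varepsilon)^n$ approximation for the permanent of a nonnegative matrix, arXiv:2609.11049.
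\bibitem{El13} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{Fi66} M. E. Fisher, On the dimer solution of planar Ising models, \emph{J. Math. Phys.} 7 (1966).
\bibitem{HL72} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972).
\bibitem{JPSS22} V. Jain, W. Perkins, A. Sah and M. Sawhney, Approximate counting and sampling via local central limit theorems, \emph{STOC} 2022.
\bibitem{Je87} M. Jerrum, Two-dimensional monomer-dimer systems are computationally intractable, \emph{J. Stat. Phys.} 48 (1987).
\bibitem{JS89} M. Jerrum and A. Sinclair, Approximating the permanent, \emph{SIAM J. Comput.} 18 (1989).
\bibitem{JS93} M. Jerrum and A. Sinclair, Polynomial-time approximation algorithms for the Ising model, \emph{SIAM J. Comput.} 22 (1993).
\bibitem{JSV04} M. Jerrum, A. Sinclair and E. Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, \emph{J. ACM} 51 (2004).
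\bibitem{Ka67} P. W. Kasteleyn, Graph theory and crystal physics, in \emph{Graph Theory and Theoretical Physics}, Academic Press, 1967.
\bibitem{KLM26} S. Kudria, J. Luo and M. Majid, Subexponential approximation of the permanent in deterministic polynomial time, arXiv:2609.10516.
\bibitem{LY52} T. D. Lee and C. N. Yang, Statistical theory of equations of state and phase transitions II, \emph{Phys. Rev.} 87 (1952).
\bibitem{LL12} C. Litterer and T. Lyons, High order recombination and an application to cubature on Wiener space, \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{OA26} OpenAI, A fully polynomial randomized approximation scheme for perfect matchings in general graphs, preprint, github.com/openai/math, 2026.
\bibitem{PR17} V. Patel and G. Regts, Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials, \emph{SIAM J. Comput.} 46 (2017).
\bibitem{Yi26} Z. Yi, Diffuse Gaussian truncation for deterministic approximate counting, arXiv:2609.04079.
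\bibitem{YZ26} Y. Yin and X. Zhang, Deterministic approximate counting beyond bounded degree, arXiv:2611.41741.
\end{thebibliography}

\end{document}
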